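# The stable complexity of a 3-manifold is its simplicial volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed hyperbolic 3-manifold has finite covers with geodesic triangulations whose average tetrahedron has volume arbitrarily close to that of the regular ideal tetrahedron. More generally, stable Matveev complexity equals simplicial volume for all compact orientable 3-manifolds with empty or toroidal boundary. This answers a question of Francaviglia, Frigerio and Martelli, and it also determines the stabilization of Petronio's orbifold complexity. The choice of covers matters: every closed hyperbolic 3-manifold has a Benjamini–Schramm convergent sequence of covers whose triangulations are all uniformly inefficient. We deduce that integral foliated simplicial volume does not have fixed price, answering a question of Frigerio, Löh, Pagliantini and Sauer.

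## 1. Introduction

Manifolds are orientable, and connected unless stated otherwise. *Hyperbolic* means complete and of finite volume. A *core* of a hyperbolic manifold is the complement of disjoint open horoball neighbourhoods of its cusps. Topological invariants of a cusped manifold are those of a core.

Let $c(M)$ be the Matveev complexity of a compact 3-manifold, the least number of vertices of a simple spine. We use the following facts from [Ma1, Ma2].

* **(M1)** If $M$ is closed and irreducible with infinite fundamental group, then $c(M)$ is the least number of tetrahedra in a triangulation of $M$, with self-adjacencies and multiple adjacencies allowed. If $M$ is cusped hyperbolic, it is the least number in an ideal triangulation.
* **(M2)** Complexity is additive under connected sum and unchanged by removing balls. It does not increase when the manifold is cut along a closed incompressible surface.

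Petronio [Pe] extended $c$ to closed 3-orbifolds.

A central problem of the theory is to compute $c$ and relate it to geometry. Exact values are known only for special families; see [HS] for a recent account. Let $v_3$ be the volume of the regular ideal tetrahedron and $\|M\|$ the simplicial volume. For hyperbolic $M$, the basic estimate is Thurston's:
$$c(M)\ \ge\ \|M\|=\operatorname{vol}(M)/v_3 .$$

A cover $M'\to M$ of degree $d$ satisfies $c(M')\le d\,c(M)$. Following Milnor and Thurston [MT], Francaviglia, Frigerio and Martelli [FFM] therefore defined the *stable complexity*
$$c_\infty(M)=\inf_{M'\to M}\frac{c(M')}{\deg (M'\to M)},$$
the infimum being over finite covers. They asked whether $c_\infty(M)=\|M\|$ [FFM, Question 6.5].

### Previous results

It is proved in [FFM] that $c_\infty(M)/\|M\|$ is bounded on closed hyperbolic 3-manifolds, and that it tends to $1$ along some sequence of them. Equality is proved there when all hyperbolic pieces of $M$ are commensurable with the figure-eight knot complement. For closed hyperbolic manifolds it is deduced from an unproved three-dimensional Ehrenpreis conjecture. The analogous equality fails for closed hyperbolic manifolds of every dimension at least four.

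The corresponding statement for the integral simplicial volume $\|\cdot\|_{\mathbb Z}$ was proved for closed hyperbolic 3-manifolds by Frigerio, Löh, Pagliantini and Sauer [FLPS], building on Löh–Pagliantini [LP]. It was extended to non-elliptic prime 3-manifolds in [FLMQ]. However, an integral singular cycle is only a map from a pseudomanifold, and gives no triangulation or spine of the target. Yoshida [Yo] records the question for triangulations as open after [FLPS]. To my knowledge, $c_\infty(M)$ was not known for any closed hyperbolic $M$.

### New results

**Theorem A.** *Let $M$ be a hyperbolic 3-manifold and $\varepsilon>0$. There is a finite cover $M'\to M$ with*
$$c(M')\le(1+\varepsilon)\operatorname{vol}(M')/v_3 .$$
*If $M$ is closed, $M'$ has a simplicial triangulation by at most this many geodesic tetrahedra.*

The conclusion passes to further covers. Hence every hyperbolic 3-manifold has a cofinal tower of regular covers with $c(M_n)\sim\operatorname{vol}(M_n)/v_3$.

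Now let $X$ be a closed orientable 3-orbifold covered with finite degree $d$ by a manifold $M$. By geometrization, such a cover exists whenever $X$ contains no bad 2-suborbifold. Put $\|X\|=\|M\|/d$, and define $c_\infty(X)$ using Petronio's complexity and all finite orbifold covers.

**Theorem B.** *Every compact 3-manifold $M$ with empty or toroidal boundary satisfies $c_\infty(M)=\|M\|$. Every orbifold $X$ as above satisfies $c_\infty(X)=\|X\|$. On these orbifolds, $c_\infty$ is additive under ordinary, cyclic and vertex connected sums.*

For unstabilized complexity, [Pe] gives only two-sided estimates under vertex sums.

Finite covers $M_n$ of a closed hyperbolic manifold $M$ *Benjamini–Schramm converge to $\mathbb H^3$* if, for every $r$, the proportion of the volume of $M_n$ with injectivity radius less than $r$ tends to $0$. Equivalently, each nontrivial element of $\pi_1M$ fixes a proportion $o(1)$ of the fibre. One might expect Theorem A to hold along every such sequence. It does not.

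**Theorem C.** *For every closed hyperbolic 3-manifold $M$ there are $\delta>0$ and finite covers $M_n$, Benjamini–Schramm converging to $\mathbb H^3$, with*
$$c(M_n)\ge(1+\delta)\|M_n\|\qquad\text{and}\qquad \|M_n\|_{\mathbb Z}\ge(1+\delta)\|M_n\| .$$

The "analog of fixed price problem" in the introduction of [FLPS] asks whether the parametrized simplicial volume $\|M\|^\alpha$ of a closed aspherical manifold is the same for all essentially free probability-preserving actions $\alpha$ of $\pi_1M$. We recall the definition in §7.

**Corollary D.** *Fixed price fails for every closed hyperbolic 3-manifold. The Bernoulli shift gives a strictly larger value than the action on the profinite completion.*

We give no bound on the degree in Theorem A. The covers in Theorem C need not be nested or regular.

### Method

We construct an isometry-invariant random point set in $\mathbb H^3$ whose Delaunay triangulation has almost optimal density (§3). We then approximate it by a periodic point set, using virtual fibering and Kechris's property MD (§4). Errors in a point set can be repaired locally, and the result always defines a genuine triangulation.

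The use of a homogeneous space of tilings together with MD is inspired by [LP, FLPS]. Periodic approximation of invariant configurations goes back to Bowen [Bo1]. Theorem C combines rigidity of efficient cycles, in the spirit of Jungreis [Ju], with the counting argument behind Bowen's $f$-invariant [Bo2]; see also [BS].

Throughout, $G=\operatorname{Isom}^+(\mathbb H^3)$.

## 2. From nets to triangulations

An *$R$-net* is a locally finite set $\Pi\subset\mathbb H^3$ with $d(x,\Pi)\le R$ for all $x$. Distinct points $p,q\in\Pi$ are *neighbours* if there is a *witness* $x$ with
$$d(x,p)=d(x,q)=d(x,\Pi).$$
Let $\deg_\Pi(p)$ be the number of neighbours of $p$. Among $R$-nets, it depends only on the points within distance $2R$ of $p$.

For each $x$, take the convex hull of the points of $\Pi$ nearest to $x$. These hulls are the cells of the *Delaunay tessellation*, a locally finite decomposition of $\mathbb H^3$ into compact convex polyhedra (see [De]; an $R$-net admits no empty horoballs or half-spaces). The cells have diameter at most $2R$, and any two vertices of a cell are neighbours.

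Write $K^r$ for the closed $r$-neighbourhood of a set $K$.

**Lemma 2.1.** *Let $N=\Gamma\backslash\mathbb H^3$ be a hyperbolic manifold with core $K$, and let $\Pi$ be a $\Gamma$-invariant $R$-net. Put*
$$s=\frac12\sum_{p\in(\Gamma\backslash\Pi)\cap K^{4R}}\deg_\Pi(p).$$
*Then $N$ has a finite cover $N'$, of some degree $e$, with $c(N')\le es$. If $N$ is closed, $N'$ has a geodesic simplicial triangulation with at most $es$ tetrahedra.*

*Proof.* The quantity $s$ is multiplicative under covers. By residual finiteness, we may thus assume that the injectivity radius exceeds $10R$ on $K^{6R}$, and prove the statement with $N'=N$.

Consider the Delaunay cells in $N$ with a vertex in $K^{4R}$, together with their faces. Totally order their vertices. Subdivide the cells in order of increasing dimension, coning from the least vertex of each cell to the faces not containing it. This gives a geodesic simplicial complex with no new vertices.

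The link of a vertex $p\in K^{4R}$ is a 2-sphere with at most $\deg_\Pi(p)$ vertices. So $p$ lies in at most $2\deg_\Pi(p)-4$ tetrahedra. Hence at most $s$ tetrahedra have all four vertices in $K^{4R}$. This finishes the closed case, where $K=N$.

In the cusped case, let $V$ be the set of vertices in $K^{2R}$. For $v\in V$ let $D(v)$ be the dual 3-cell in the barycentric subdivision. The union $Y=\bigcup_{v\in V}D(v)$ is a regular neighbourhood of the subcomplex spanned by $V$. It is therefore a compact 3-manifold containing $K$ in its interior.

The polyhedron $P=\bigcup_{v\in V}\partial D(v)$ lies in the dual 2-skeleton. So it is simple, and its vertices are barycentres of tetrahedra meeting $V$. There are at most $s$ of these. After removing a ball from each $D(v)$, the manifold $Y$ collapses to $P$. Thus $c(Y)\le s$.

The tori $\partial K$ are $\pi_1$-injective in $N$, hence incompressible in $Y$. Split $Y$ into irreducible pieces along spheres disjoint from $K$, and then cut along $\partial K$. By (M2), $c(K)\le c(Y)\le s$. ∎

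## 3. An efficient random net

**Proposition 3.1.** *For every $\varepsilon>0$ there are $R$ and a random $R$-net $\Pi$ with $G$-invariant law, whose points are at mutual distance at least $\log 2$, such that for every Borel set $A$,*
$$\mathbb E\ \frac12\sum_{p\in\Pi\cap A}\deg_\Pi(p)\ \le\ (1+\varepsilon)\frac{\operatorname{vol}(A)}{v_3}.$$

The proof occupies this section.

### The horoball packing

Let $\mathcal T$ be the tiling of $\mathbb H^3$ by regular ideal tetrahedra. Its orientation-preserving symmetry group is the nonuniform lattice $\Lambda=\mathrm{PGL}_2(\mathcal O)$, where $\mathcal O=\mathbb Z[e^{2\pi i/3}]$. Let $\mathcal B$ be the $\Lambda$-invariant Ford horoball packing.

Each $B\in\mathcal B$ has upper half-space coordinates $(z,t)$ in which $B=\{t\ge1\}$, and the edges of $\mathcal T$ entering $B$ are the vertical lines over $\mathcal O$. In these coordinates, the horoball $B'$ centred at a reduced fraction $z_0=a/b$ has Euclidean diameter $|b|^{-2}$. If $|b|=1$, it is tangent to $B$, and the two centres are joined by an edge of $\mathcal T$. Otherwise $|b|^2\ge3$.

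Let $u_B(x)$ be the exponential of the signed distance from $x$ to $\partial B$, negative inside $B$. For $x=(z,t)$,
$$u_B(x)=\frac1t,\qquad u_B(x)\,u_{B'}(x)=|b|^2\Big(1+\frac{|z-z_0|^2}{t^2}\Big). \tag{1}$$
So $u_Bu_{B'}\ge1$ for distinct horoballs, and $u_Bu_{B'}\ge3$ unless they are tangent.

Every point of $\mathbb C$ is within $1/\sqrt3$ of $\mathcal O$. If $B$ minimizes $u_B(x)$, then (1) gives $t^2+|z-z_0|^2\ge1$ for all $z_0\in\mathcal O$. Hence
$$t\ge\sqrt{2/3}\quad\text{in the coordinates of a minimizing horoball.} \tag{2}$$

### The net

Fix an integer $m\ge100$. Independently for each $B\in\mathcal B$ and each $j\ge0$, choose a uniformly random coset $L_{B,j}$ of $2^jm\mathcal O$ in $\mathcal O$. Put
$$\Pi_B=\bigcup_{j\ge0}L_{B,j}\times\{2^jm\},\qquad \Pi=\bigcup_{B\in\mathcal B}\Pi_B .$$
The coordinates of $B$ are unique up to maps $z\mapsto\zeta z+a$ with $\zeta\in\mathcal O^\times$ and $a\in\mathcal O$. So the law of $\Pi$ is $\Lambda$-invariant.

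For $x=(z,t)$ and $p=(w,s)$ we have
$$2\cosh d(x,p)=\frac{|z-w|^2+s^2+t^2}{st}. \tag{3}$$
Thus $\Pi_B$ is $(\log2)$-separated. So is $\Pi$, since $\Pi_B$ lies at depth at least $\log m$ in $B$. Formula (3) also gives
$$m\,u_B(x)\ \le\ 2\cosh d(x,\Pi_B)\ \le\ \frac{\frac43m^2+t^2}{mt}. \tag{4}$$
The upper bound uses the nearest point of level $j=0$. All constants below are independent of $m$.

### Neighbours in one horoball

There is a constant $C_0$ such that any point of $\Pi_B$ nearest to $x=(z,t)$ lies within $C_0$ of $(z,\max(t,m))$. There are two cases.

* If $t\ge m$, use the level of height $s$ with $s\le t<2s$. Then (3) gives $2\cosh d(x,\Pi_B)<4$.
* If $t\le m$, then (3) and (4) show that a nearest point $(w,s)$ satisfies $(|z-w|^2+s^2)/s\le7m/3$. So $m\le s\le7m/3$ and $|z-w|\le7m/3$.

Together with (2), this shows that $\Pi$ is an $R$-net for $R=\log m+C_0+1$. It also shows that neighbours lying in the same $\Pi_B$ are within $2C_0$ of each other. By separation, each $p\in\Pi_B$ has at most a constant number $C_1$ of neighbours in $\Pi_B$.

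### Neighbours in different horoballs

Let $p\in\Pi_B$ and $q\in\Pi_{B'}$ be neighbours with witness $x$, where $B\ne B'$. Let $B_0$ minimize $u_{B_0}(x)$, and put $t_0=1/u_{B_0}(x)$.

One of $B,B'$ differs from $B_0$. By (1), its value of $u$ at $x$ is at least $t_0$. So (4) gives
$$mt_0\le2\cosh d(x,\Pi)\le\frac{\frac43m^2+t_0^2}{mt_0},$$
and therefore $t_0^2\le2$. Using (2), we get
$$2\cosh d(x,\Pi)\le m\Big(\frac43+\frac2{m^2}\Big)\sqrt{\frac32}<1.7\,m .$$
By (4), both $u_B(x)$ and $u_{B'}(x)$ are less than $1.7$. Their product is less than $3$, so **$B$ and $B'$ are tangent**.

Work in the coordinates of $B$, with $x=(z,t)$ and $B'$ centred at $z_0\in\mathcal O$. By (1), $t\le u_{B'}(x)<1.7$ and $|z-z_0|<\sqrt2\,t<3$.

A point of $\Pi_B$ of level $j\ge1$ has $2\cosh d(x,\cdot)\ge2m/t$, which exceeds the upper bound in (4). Hence $p=(w,m)$, where $w$ is a point of $L_{B,0}$ nearest to $z$.

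The Euclidean Voronoi cells of $L_{B,0}$ are regular hexagons of side $m/\sqrt3$. The disc of radius $3$ about $z_0$ meets at most three of them. It meets more than one for only $O(m)$ of the $m^2$ choices of $L_{B,0}$. Thus, given $B$ and $B'$, there are at most three candidates for $p$, and only one except with probability $O(1/m)$. The same holds for $q$.

Consequently, for each edge of $\mathcal T$, the expected number of neighbouring pairs joining its two horoballs is at most $1+O(1/m)$.

### The count

Let $\Lambda_0<\Lambda$ be torsion-free of finite index, with Borel fundamental domain $F_0$. Suppose $\Lambda_0\backslash\mathbb H^3$ has $k$ tetrahedra. Its volume is $kv_3$. It has $k$ edges, because every edge has valence six.

Every point of $\Pi$ lies on an edge of $\mathcal T$. A given end of an edge carries a point of level $j$ with probability $(2^jm)^{-2}$. Therefore
$$\mathbb E\ \frac12\sum_{p\in\Pi\cap F_0}\deg_\Pi(p)\le k\big(1+O(1/m)\big)+C_1k\sum_{j\ge0}(2^jm)^{-2}=k\big(1+O(1/m)\big).$$

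Finally, replace $\Pi$ by $g\Pi$, where $g\Lambda_0$ is an independent Haar-random point of $G/\Lambda_0$. The resulting law is well defined and $G$-invariant. By unfolding, the expectation in the proposition equals $\operatorname{vol}(A)/\operatorname{vol}(F_0)$ times the expectation just estimated. Taking $m$ large proves Proposition 3.1. ∎

## 4. Periodic approximation and proof of Theorem A

A residually finite group $\Gamma$ has *property MD* [Ke] if every probability-preserving action of $\Gamma$ on a standard space $X$ is weakly contained in its action on $[0,1]\times\widehat\Gamma$. Here $\Gamma$ acts trivially on $[0,1]$ and by translation on its profinite completion $\widehat\Gamma$.

Explicitly, let $\phi$ be a finite-valued measurable function on $X$ and let $F\subset\Gamma$ be finite. Then the law of $(\phi(\gamma x))_{\gamma\in F}$ can be approximated arbitrarily well by the law of $(\psi(s,\gamma y))_{\gamma\in F}$, for measurable functions $\psi$ on $[0,1]\times\widehat\Gamma$.

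Free groups and surface groups have MD. So does a residually finite extension of a finitely generated MD group with quotient $\mathbb Z$; see [Ke] and [BT, Theorem 1.4 and the discussion after it]. Thus fundamental groups of fibred hyperbolic 3-manifolds have MD. By Agol [Ag] and Wise [Wi], every hyperbolic 3-manifold has a fibred finite cover.

**Lemma 4.1.** *Let $\Gamma$ have MD and act freely on a countable set $Z$. Let $\nu$ be an invariant probability measure on the space $2^Z$ of subsets of $Z$. Let $f:2^Z\to\mathbb R$ depend on finitely many coordinates. For every $\eta>0$ there is a set $A\subset Z$, invariant under a finite-index subgroup $\Gamma'$, with*
$$\frac1{[\Gamma:\Gamma']}\sum_{\gamma\in\Gamma/\Gamma'}f(\gamma A)\le\int f\,d\nu+\eta .$$

*Proof.* Choose a finite set $Z_1$ of points in distinct orbits, and a finite $F\subset\Gamma$, so that $f$ depends only on the coordinates in $F^{-1}Z_1$. Put $\phi(A)=A\cap Z_1$. Then $f(A)=h\big((\phi(\gamma A))_{\gamma\in F}\big)$ for some function $h$.

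By MD, there is $\psi:[0,1]\times\widehat\Gamma\to2^{Z_1}$ for which the mean of $h\big((\psi(s,\gamma y))_{\gamma\in F}\big)$ is less than $\int f\,d\nu+\eta$. By Fubini, this holds for some fixed $s$. Approximating $\psi(s,\cdot)$ in measure, we may take it to be a function $\psi$ on a finite quotient $\Gamma/\Gamma'$.

For $y\in\Gamma/\Gamma'$ put
$$A_y=\{\gamma^{-1}z:\ \gamma\in\Gamma,\ z\in\psi(\gamma y)\}.$$
Then $A_{\gamma y}=\gamma A_y$ and $\phi(\gamma A_y)=\psi(\gamma y)$. Take $A=A_y$ for the identity coset $y$. ∎

**Proof of Theorem A.** We may assume that $M=\Gamma\backslash\mathbb H^3$ is fibred. Take $\Pi$ and $R$ from Proposition 3.1. Put $R'=R+2$, and let $K$ be a core of $M$. Inside a convex fundamental polyhedron, choose a bounded Borel set $W$ mapping bijectively onto $K^{4R'}$. Then $\operatorname{vol}(\overline W)\le\operatorname{vol}(M)$.

*Step 1: discretize.* For each integer $i\ge4$, choose a $\Gamma$-invariant $(1/i)$-net $Z_i$. Choose also an equivariant Borel map $\pi_i:\mathbb H^3\to Z_i$ moving points by at most $1/i$. Then $\pi_i$ is injective on $\Pi$, and $\pi_i\Pi$ is an $(R+1)$-net.

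Fix $\Pi$ and $p,q\in\Pi$. If $\pi_ip$ and $\pi_iq$ are neighbours for infinitely many $i$, their witnesses subconverge to a witness for $p$ and $q$. Only finitely many $q$ are candidates for a given $p$. Hence
$$\limsup_{i\to\infty}\sum_{p\in\pi_i\Pi\cap W}\deg_{\pi_i\Pi}(p)\le\sum_{p\in\Pi\cap\overline W}\deg_\Pi(p).$$
By separation, these sums are bounded independently of $i$ and $\Pi$. The reverse Fatou lemma lets us fix $i$ with
$$\mathbb E\ \frac12\sum_{p\in\pi_i\Pi\cap W}\deg_{\pi_i\Pi}(p)\le(1+2\varepsilon)\|M\| .$$
Put $Z=Z_i$. Let $\nu$ be the law of $\pi_i\Pi$, a $\Gamma$-invariant measure on $2^Z$.

*Step 2: repair.* For an arbitrary subset $A\subset Z$, define
$$A^+=A\cup\{z\in Z:\ d(z,A)>R+1\}.$$
This operation is equivariant. The set $A^+$ is always an $R'$-net, and $A^+=A$ for $\nu$-almost every $A$. Put
$$f(A)=\frac12\sum_{p\in A^+\cap W}\deg_{A^+}(p).$$
This function depends only on the finitely many coordinates within $3R'$ of $W$. By Step 1, $\int f\,d\nu\le(1+2\varepsilon)\|M\|$.

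*Step 3: make periodic.* Lemma 4.1 gives a set $A$, invariant under a subgroup $\Gamma'$ of finite index $d$, with
$$\sum_{\gamma\in\Gamma/\Gamma'}f(\gamma A)\le(1+3\varepsilon)\,d\,\|M\| .$$
The left side is exactly the quantity $s$ of Lemma 2.1 for the $R'$-net $A^+$, the manifold $\Gamma'\backslash\mathbb H^3$, and the preimage of $K$. That lemma proves the theorem with $3\varepsilon$ in place of $\varepsilon$. ∎

## 5. Proof of Theorem B

**Manifolds.** Theorem A and Thurston's bound give $c_\infty=\|\cdot\|$ for closed and cusped hyperbolic manifolds. By [FFM], $c_\infty$ vanishes on Seifert manifolds, and is additive over connected sums and JSJ pieces (Corollary 5.3 and Proposition 5.10 there). Simplicial volume has the same properties [So]. Geometrization now gives the equality for closed manifolds.

For manifolds with boundary, additivity reduces us to irreducible $M$. Both invariants vanish on the solid torus, so we may assume that $\partial M$ is incompressible. Applying (M2) in every cover shows that $c_\infty$ does not increase under cutting along incompressible tori. Cutting $M$ into its JSJ pieces gives $c_\infty(M)\ge\|M\|$. Cutting the double $DM$ gives
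$$2c_\infty(M)\le c_\infty(DM)=\|DM\|=2\|M\| .$$

**Orbifolds.** Petronio's complexity agrees with Matveev's on manifolds. Passing to a manifold cover therefore gives $c_\infty(X)\le\|X\|$.

Conversely, let $X'\to X$ be a finite cover, and let $P$ be a spine realizing $c(X')$. By definition [Pe], $P$ is simple and has at most $c(X')$ vertices. It meets the singular set transversely, at surface points of $P$ and away from the vertices of the singular set. Its complementary regions are discal orbifolds.

Let $M'\to X'$ be a manifold cover of degree $e$. The preimage of $P$ is simple, has at most $e\,c(X')$ vertices, and its complementary regions are balls. Thus
$$e\,c(X')\ge c(M')\ge\|M'\|=e\|X'\| .$$
Hence $c_\infty(X)\ge\|X\|$.

Finally, let $X$ be a connected sum of $X_1$ and $X_2$ of any type. In a manifold cover of degree $d$, the summing 2-orbifold lifts to a union of spheres. Cutting along these spheres and capping off preserves total simplicial volume. It produces possibly disconnected degree-$d$ manifold covers of $X_1$ and $X_2$. So $\|X\|=\|X_1\|+\|X_2\|$. ∎

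## 6. Inefficient covers: proof of Theorem C

Passing to a finite cover, assume that $M=\Gamma\backslash\mathbb H^3$ is closed and fibred. Write $\Gamma=\Gamma_S\rtimes\langle\tau\rangle$, where $\Gamma_S$ is the fundamental group of a fibre of genus $g\ge2$. Let $a,b$ be the first pair of standard generators of $\Gamma_S$.

Let $\mathcal X=G/\Lambda$ be the space of regular ideal tilings. Give it the quotient of a right-invariant Riemannian metric on $G$. Each $h\in G$ acts on $\mathcal X$ with Lipschitz constant at most $\|\operatorname{Ad}h\|$.

We first show that efficient triangulations produce almost equivariant maps to $\mathcal X$. We then show, by an entropy count, that random actions of $\Gamma_S$ admit no such maps.

### 6.1 Efficient cycles give tilings

A finite $\Gamma$-set $Y$ defines a possibly disconnected cover $N=\Gamma\backslash(\mathbb H^3\times Y)$. Let $\ell(N)$ be the sum of $\min(c,\|\cdot\|_{\mathbb Z})$ over its components. Then $\ell(N)\ge\|N\|$. Fix a bounded Borel fundamental domain $D$ for $\Gamma$.

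**Lemma 6.1.** *Suppose that the covers $N_n$ defined by finite $\Gamma$-sets $Y_n$ satisfy $\ell(N_n)/\|N_n\|\to1$. Give $D\times Y_n$ the uniform probability measure. Then there are Borel maps $\varphi_n:D\times Y_n\to\mathcal X$ whose laws form a tight family, and such that for every $\gamma\in\Gamma$,*
$$d\big(\varphi_n(o,\gamma y),\,\gamma\varphi_n(o,y)\big)\to0\quad\text{in probability.}$$

*Proof.* Fix a tile $\Delta_0$ of $\mathcal T$, with centre $x_0$. We use three standard facts about geodesic tetrahedra (see [FFM, §2]). Convergence means convergence of vertices in $\overline{\mathbb H^3}$.

* Volume is at most $v_3$, with equality only for regular ideal tetrahedra.
* Volume is continuous wherever at least three vertices are distinct.
* Tetrahedra whose volumes tend to $v_3$ converge to $\Delta_0$ after being moved by suitable elements of $G$.

Straighten a minimal triangulation or integral cycle on each component of $N_n$. This gives a list of $t_n=\ell(N_n)$ oriented geodesic tetrahedra, with faces paired so that boundary orientations cancel. The dual graph of the pairing is 4-valent. Almost every point of $N_n$ is covered with signed multiplicity one.

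The signed volumes sum to $\operatorname{vol}(N_n)=(1-o(1))t_nv_3$. So their deficits from $v_3$ sum to $o(t_n)$.

The unsigned multiplicity $\kappa$ satisfies $\kappa\ge1$ and $\int(\kappa-1)=o(t_n)$. Define the *overlap* of a tetrahedron to be the volume of its part lying over $\{\kappa\ge2\}$. The overlaps sum to at most $2\int(\kappa-1)=o(t_n)$.

Call a tetrahedron *good* if every tetrahedron within $L_n$ steps in the dual graph has signed volume greater than $v_3-\varepsilon_n$ and overlap less than $\varepsilon_n$. If $\varepsilon_n\to0$ and $L_n\to\infty$ slowly enough, all but $o(t_n)$ tetrahedra are good.

Lifting gives a family $\mathcal C(y)$ of tetrahedra in $\mathbb H^3$ for each $y\in Y_n$, with $\mathcal C(\gamma y)=\gamma\,\mathcal C(y)$. For the good lifts $\Delta$, choose elements $g_\Delta\in G$ equivariantly, so that $g_\Delta^{-1}\Delta\to\Delta_0$ uniformly as $n\to\infty$.

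*Claim. If $\Delta_n,\Delta_n'\in\mathcal C(y_n)$ are good and $g_{\Delta_n}^{-1}g_{\Delta_n'}\to h$ along a subsequence, then $h\in\Lambda$.*

Translate by $g_{\Delta_n}^{-1}$, so that $\Delta_n\to\Delta_0$ and $\Delta'_n\to h\Delta_0$. A tetrahedron paired with $\Delta_n$ along a face is positively oriented, so it lies on the other side of that face. Its volume tends to $v_3$. It therefore converges to the adjacent tile of $\mathcal T$. By induction, every tile is a limit of members of the translated families.

Choose a tile whose interior meets that of $h\Delta_0$, and members $\Delta_n''$ converging to it. The volume of $\Delta_n'\cap\Delta''_n$ is bounded below for large $n$, while the overlap of $\Delta_n'$ tends to $0$. So eventually $\Delta'_n=\Delta''_n$. Thus $h\Delta_0$ is a tile, which implies $h\in\Lambda$. This proves the claim.

The image of a random $(o,y)\in D\times Y_n$ is uniform in $N_n$. So, with probability tending to $1$, the point $o$ lies in a good $\Delta\in\mathcal C(y)$. In that case choose such a $\Delta$ and put $g_n(o,y)=g_\Delta$. Otherwise put $g_n(o,y)=1$. Define $\varphi_n=g_n\Lambda$.

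For fixed $r$, the part of a good $\Delta$ outside the ball $B(g_\Delta x_0,r)$ has volume at most $\operatorname{vol}(\Delta_0\setminus B(x_0,r))+o(1)$. It follows that the laws of $g_n$ are tight in $G$.

Fix $\gamma$. With probability tending to $1$, both $g_n(o,y)$ and $\gamma^{-1}g_n(o,\gamma y)$ are attached to good members of $\mathcal C(y)$. By tightness and the claim, the distance from
$$g_n(o,y)^{-1}\gamma^{-1}g_n(o,\gamma y)$$
to $\Lambda$ tends to $0$ in probability. Multiplying on the left by the tight sequence $\gamma g_n(o,y)$ finishes the proof. ∎

### 6.2 An entropy obstruction

Suppose $\Gamma_S$ acts on a probability space, preserving the measure. For a finite-valued measurable function $P$, put
$$\Phi(P)=H(P,P\circ a)+H(P,P\circ b)-3H(P),$$
where $H$ is Shannon entropy with natural logarithms. Equivalently,
$$\Phi(P)=H(P\circ a\mid P)+H(P\circ b\mid P)-H(P).$$
Write $[n]=\{1,\dots,n\}$, with the uniform measure.

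**Lemma 6.2.** *Let $\rho\in\operatorname{Hom}(\Gamma_S,\operatorname{Sym}(n))$ be uniformly random, and put $k=\lfloor n^{1/4}\rfloor$. With probability tending to $1$, every $P:[n]\to[k]$ has $\Phi(P)\ge-1$.*

*Proof.* First let $a,b$ act by independent uniform permutations. The *type* of $P$ consists of the counts
$$n_i=|P^{-1}(i)|,\qquad n^s_{ij}=|\{x:P(x)=i,\ P(sx)=j\}|\quad(s=a,b).$$
There are at most $(n+1)^{2k^2}$ types, and the type determines $\Phi$.

Let $T,T_a,T_b$ be the multinomial coefficients of these three arrays. There are $T$ functions with the counts $n_i$. For each of them, the probability that $s$ produces the counts $n^s_{ij}$ is
$$\frac{(\prod_i n_i!)^2}{n!\,\prod_{i,j} n^s_{ij}!}=\frac{T_s}{T^2}.$$
By the usual entropy bounds on multinomial coefficients, the expected number of functions of the given type is
$$T_aT_bT^{-3}\le(n+1)^{3k}e^{n\Phi}.$$
So the probability that some $P$ has $\Phi(P)<-1$ is at most $e^{-n+o(n)}$.

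Now return to $\rho$. By Frobenius's formula, the number of ways to write $\sigma\in\operatorname{Sym}(n)$ as a product of $q\ge1$ commutators is
$$(n!)^{2q-1}\sum_\chi\frac{\chi(\sigma)}{\chi(1)^{2q-1}},$$
the sum being over irreducible characters. Their number is the partition number $p(n)=e^{o(n)}$.

Taking $q=g-1$, any prescribed values of $\rho(a),\rho(b)$ have at most $(n!)^{2g-3}p(n)$ extensions. Taking $q=g$ and $\sigma=1$, there are at least $(n!)^{2g-1}$ homomorphisms. So the law of $(\rho(a),\rho(b))$ is at most $p(n)$ times the uniform law. The lemma follows. ∎

**Lemma 6.3.** *Let $\mu$ be a $\Gamma_S$-invariant Borel probability measure on $\mathcal X$. There is a finite-valued function $P$, continuous $\mu$-almost everywhere, with $\Phi(P)<-1$.*

*Proof.* The measure $\mu$ has no atoms. Indeed, an atom would have finite orbit, so a finite-index subgroup of $\Gamma_S$ would lie in a conjugate of $\Lambda_0$. This subgroup is a doubly degenerate closed surface group. By the Thurston–Canary covering theorem [Ca], such a subgroup of a lattice is a virtual fibre group. But virtual fibre groups of the cusped manifold $\Lambda_0\backslash\mathbb H^3$ are free, a contradiction.

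For $0<r\le1$, take a maximal $r$-separated subset of $\mathcal X$. Partition $\mathcal X$ into its countably many Voronoi cells, breaking ties measurably.

There is a constant $C$, independent of $r$, such that the image of any cell under $a^{\pm1}$ or $b^{\pm1}$ meets at most $C$ cells. This holds because these maps are Lipschitz, and $r$-separated points in a ball of $\mathcal X$ lift to $r$-separated points in a ball of $G$ of the same radius. Since $\mu$ has no atoms, the largest measure $\eta$ of a cell tends to $0$ with $r$.

Let $I(x)$ be minus the logarithm of the measure of the cell containing $x$. For $u>0$, let $P_u$ record the cell of $x$ if $I(x)\le u$, and take the value $*$ otherwise. It has at most $e^u$ values other than $*$. For $s\in\{a,b\}$ put
$$\beta_s(u)=\mu\{x:\ I(x)>u\ge I(sx)\}.$$
Given a value $P_u(x)\ne*$, there are at most $C$ possibilities for $P_u(sx)$. Given $P_u(x)=*$, first reveal whether $P_u(sx)=*$, and then its value. This shows that
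$$H(P_u\circ s\mid P_u)\le\log(2C)+u\,\beta_s(u).$$

For each cell $Q$, the set $s^{-1}Q$ meets at most $C$ cells. Hence, for $v>0$,
$$\mu\{x:\ I(x)>I(sx)+v\}\le\sum_Q Ce^{-v}\mu(Q)=Ce^{-v}.$$
Therefore
$$\int_0^\infty\beta_s(u)\,du=\int\big(I(x)-I(sx)\big)_+\,d\mu\le C .$$
Since $\int^\infty du/u$ diverges, there are arbitrarily large $u$ with $u(\beta_a(u)+\beta_b(u))\le1$. Choose one for which also $\mu\{P_u=*\}\le1/2$. Then
$$\Phi(P_u)\le2\log(2C)+1-\tfrac12\log(1/\eta).$$
This is less than $-2$ for small $r$. Finally, approximate $P_u$ in measure by a function with the same values whose level sets have null boundary. ∎

### 6.3 The covers

Let $\Gamma$ act on
$$Y_n=\operatorname{Hom}(\Gamma_S,\operatorname{Sym}(n))\times\mathbb Z/n\times[n]$$
by
$$\sigma(\rho,j,i)=(\rho,j,\rho(\sigma)i)\quad(\sigma\in\Gamma_S),\qquad \tau(\rho,j,i)=(\rho^\tau,j+1,i),$$
where $\rho^\tau(\sigma)=\rho(\tau^{-1}\sigma\tau)$. These formulas respect the relations of the semidirect product. Let $N_n$ be the associated cover.

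An element outside $\Gamma_S$ has no fixed points for large $n$. For $1\ne\sigma\in\Gamma_S$, Magee and Puder [MP, Theorem 1.2] prove that the expected number of fixed points of $\rho(\sigma)$ is $O(1)$. So $\sigma$ fixes a proportion $O(1/n)$ of $Y_n$. Thus $N_n$ Benjamini–Schramm converges to $\mathbb H^3$.

We claim that
$$\liminf_{n\to\infty}\ \ell(N_n)/\|N_n\|>1. \tag{5}$$
Otherwise, pass to a subsequence and take $\varphi_n$ from Lemma 6.1. Each triple $\xi=(o,\rho,j)$ gives a map
$$\varphi_\xi:[n]\to\mathcal X,\qquad \varphi_\xi(i)=\varphi_n(o,(\rho,j,i)).$$
Let $\mu_\xi$ be its law, and choose $\xi$ uniformly at random.

By tightness, there are compact sets $K_l\subset\mathcal X$ with $\mathbb E\,\mu_\xi(\mathcal X\setminus K_l)\le4^{-l}$ for all $n$ and $l$. By Markov's inequality, with probability at least $1/2$,
$$\mu_\xi(\mathcal X\setminus K_l)\le2^{-l}\quad\text{for all }l\ge2. \tag{6}$$
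Also, for each standard generator $s$ of $\Gamma_S$, the error
$$\frac1n\sum_{i=1}^n\min\big\{1,\ d(\varphi_\xi(\rho(s)i),\,s\varphi_\xi(i))\big\}$$
tends to $0$ in probability. For large $n$ we can therefore choose $\xi_n=(o_n,\rho_n,j_n)$ so that (6) holds, the errors tend to $0$, and $\rho_n$ satisfies the conclusion of Lemma 6.2.

By (6), a subsequence of $\mu_{\xi_n}$ converges weakly to a probability measure $\mu$. For each generator $s$, the law of $\big(\varphi_{\xi_n}(i),\varphi_{\xi_n}(\rho_n(s)i)\big)$ converges to that of $(x,sx)$, where $x$ has law $\mu$. The two marginals agree, so $\mu$ is $\Gamma_S$-invariant.

Take $P$ from Lemma 6.3. Then $\Phi(P\circ\varphi_{\xi_n})\to\Phi(P)<-1$. The functions $P\circ\varphi_{\xi_n}$ take boundedly many values, so this contradicts the choice of $\rho_n$. This proves (5).

It remains to choose connected components. Fix $\delta>0$ with $\ell(N_n)\ge(1+2\delta)\|N_n\|$ for large $n$. Every component has $\ell/\|\cdot\|\le C_M$, where $C_M=c(M)/\|M\|$. So the components with $\ell/\|\cdot\|\ge1+\delta$ carry at least a proportion $\delta/C_M$ of the volume.

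Choose $r_n\to\infty$ so slowly that the proportion $\theta_n$ of $N_n$ with injectivity radius less than $r_n$ tends to $0$. In one of the components just described, that proportion is at most $C_M\theta_n/\delta$. Take it as $M_n$. ∎

## 7. Proof of Corollary D

Let $M$ be closed hyperbolic, put $\Gamma=\pi_1M$, and let $z$ be an integral fundamental cycle. For a probability-preserving action $\alpha$ on $(X,\mu)$, consider the chain complex
$$L^\infty(X;\mathbb Z)\otimes_{\mathbb Z\Gamma}C_*(\widetilde M;\mathbb Z).$$
The norm of $\sum f_j\otimes\sigma_j$, with the $\sigma_j$ in distinct orbits, is $\sum\int|f_j|\,d\mu$. The parametrized simplicial volume $\|M\|^\alpha$ is the infimum of the norms of the cycles $z+\partial w$ in this complex.

For the action on $\widehat\Gamma$, this infimum is the stable integral simplicial volume [LP]. The latter equals $\|M\|$ by [FLPS], or by Theorem A.

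Now let $\alpha$ be the Bernoulli shift on $X=\{0,1\}^\Gamma$ with the uniform product measure. Consider a cycle $z+\partial w$. By $L^1$-approximation, and at an arbitrarily small cost in norm, we may assume that the coefficients of $w$ depend on finitely many coordinates.

Let $M_n=\Gamma_n\backslash\mathbb H^3$ be the covers of Theorem C, of degrees $d_n$. A labelling $\lambda:\Gamma/\Gamma_n\to\{0,1\}$ defines an equivariant map
$$\Gamma/\Gamma_n\to X,\qquad y\mapsto(\lambda(\gamma^{-1}y))_{\gamma\in\Gamma}.$$
Pulling back coefficients turns $z+\partial w$ into an integral fundamental cycle of $M_n$.

Choose $\lambda$ and $y$ uniformly at random. By Benjamini–Schramm convergence, the law of the image of $y$ converges weakly to the Bernoulli measure. So the expected norm of the pulled-back cycle, divided by $d_n$, converges to the norm of $z+\partial w$. Therefore
$$\|M\|^\alpha\ \ge\ \limsup_{n\to\infty}\frac{\|M_n\|_{\mathbb Z}}{d_n}\ \ge\ (1+\delta)\|M\| .$$
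Both actions are essentially free, so fixed price fails. ∎
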